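\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\sm}{\setminus}
\newcommand{\se}{\subseteq}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\rank}{rk}

\begin{document}
\title{\scshape On the intersection of uncountable matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove the {\sl matroid intersection conjecture} of Nash-Williams for finitary matroids on ground sets of arbitrary cardinality.

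More generally, its conclusion holds whenever each of the two matroids is a direct sum of a nearly finitary matroid and the dual of one.

In particular, we obtain a matroidal proof of the infinite Menger theorem, and the packing/covering theorem for all families of finitary and cofinitary matroids.
\end{abstract}

\section{Introduction}

Edmonds' intersection theorem describes the largest common independent sets of two finite matroids. For infinite matroids, size carries too little information, and one asks instead for the structure that certifies optimality. Matroids $M$ and $N$ on a set $E$ have the \emph{intersection property} if some set $I$, independent in both, can be partitioned into sets $J_1$ and $J_2$ with
\[
\cl_M(J_1)\cup\cl_N(J_2)=E.
\]
A matroid is \emph{finitary} if it has no infinite circuit, and \emph{cofinitary} if its dual is finitary. The following conjecture of Nash-Williams was published by Aharoni and Ziv~\cite{AZ}.

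\begin{con}\label{con:NW}
Every two finitary matroids on the same ground set have the intersection property.
\end{con}

It contains Aharoni's infinite K\"onig theorem~\cite{Aharoni}. Aigner-Horev, Carmesin and Fr\"ohlich~\cite{ACF} showed that it even implies the infinite Menger theorem of Aharoni and Berger~\cite{AB}, and proposed this as a route to a matroidal proof of that theorem.

The same question can be asked for the general infinite matroids of~\cite{axioms}. The finite circuits of such a matroid $M$ are the circuits of a finitary matroid $M^{\fin}$. One calls $M$ \emph{nearly finitary} if every base of $M^{\fin}$ can be turned into a base of $M$ by deleting finitely many elements, and \emph{nearly cofinitary} if its dual $M^*$ is nearly finitary. In~\cite{ACF} the intersection property is proved for a nearly finitary matroid paired with a nearly cofinitary one. This does not cover two finitary matroids. For these, Aharoni and Ziv~\cite{AZ} treated the case that one is a countable direct sum of matroids of finite rank, and Jo\'o settled the countable case.

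\begin{thm}[Jo\'o~\cite{JooCountable}]\label{thm:joo}
Conjecture~\ref{con:NW} holds for countable ground sets.
\end{thm}

Still for countable ground sets, Jo\'o extended this to matroids each of which is nearly finitary or nearly cofinitary~\cite{JooCountable}, and to direct sums of a finitary and a cofinitary matroid~\cite{JooPC}. As a step towards the uncountable case, he found a matroidal form of Aharoni's popular vertex method~\cite{JooWaste}. For arbitrary matroids the intersection property can fail, by a recent countable example of OpenAI~\cite{OpenAI}.\footnote{The preprint~\cite{Zypen} claims the intersection property for all matroids, which is incompatible with this example.}

A proof of Conjecture~\ref{con:NW}, and of packing/covering for finitary matroids, by iterated nonstandard extensions was announced in a preprint of Alam~\cite{Alam}. We have not checked that argument and know of no confirmation of it; the later paper~\cite{OpenAI} still treats the finitary statement as a conjecture. Nothing from~\cite{Alam} is used here.

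\subsection{Our results}

We work in ZFC, and ground sets may have any cardinality.

\begin{thm}\label{thm:finitary}
Conjecture~\ref{con:NW} is true.
\end{thm}

The only intersection theorem used in the proof is Theorem~\ref{thm:joo}. Together with the reduction in~\cite{ACF}, we therefore obtain the matroidal proof of the infinite Menger theorem asked for there.

From Theorem~\ref{thm:finitary} we derive our main result. It contains the intersection theorems of~\cite{AZ,ACF,JooCountable,JooPC} quoted above, as well as the one announced in~\cite{Alam}.

\begin{thm}\label{thm:main}
Let $M$ and $N$ be matroids on the same ground set, each a direct sum of a nearly finitary and a nearly cofinitary matroid. Then $M$ and $N$ have the intersection property.
\end{thm}

\noindent
Either summand may be empty. The hypothesis cannot be dropped for even one of the two matroids; see Section~\ref{sec:applications}.

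A \emph{packing/covering partition} for a family $(M_k\mid k\in K)$ of matroids on $E$ is a partition $E=P\cup Q$ such that the matroids $M_k|P$ have pairwise disjoint spanning sets and the matroids $M_k/P$ have independent sets whose union is $Q$. Bowler and Carmesin~\cite{BC} introduced this notion and asked whether every family of finitary matroids has such a partition. The next statement answers their question; for countable $E$ it is due to Jo\'o~\cite{JooPC}.

\begin{cor}\label{cor:pc}
Every family of matroids on a common ground set, each a direct sum of a finitary and a cofinitary matroid, has a packing/covering partition.
\end{cor}

The main step towards Theorem~\ref{thm:finitary} concerns \emph{hindrances}, the obstructions of Aharoni and Ziv. These, and clubs, are defined in Section~\ref{sec:pre}.

\begin{thm}\label{thm:contract}
Let $(M,N)$ be an unhindered pair of finitary matroids on $E$, and let $\lambda$ be a regular uncountable cardinal. Then $(M/X,N/X)$ is unhindered for all $X$ in some club of $[E]^{<\lambda}$.
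\end{thm}

Stationary sets of obstructions go back to Aharoni, Nash-Williams and Shelah~\cite{ANS}, and turning them into a single hindrance is central to~\cite{Aharoni,AB}. In those papers the obstructions lie along one well-ordered chain. Theorem~\ref{thm:contract} deals with all of $[E]^{<\lambda}$ at once, which makes the induction on cardinality short, also at singular cardinals. To start that induction we need to know that almost all countable restrictions of an unhindered pair are well behaved. We obtain this by first running the same induction on another pair, in which the roles of $M$ and $N$ are reversed.

Section~\ref{sec:pre} collects the tools. Theorem~\ref{thm:contract} is proved in Section~\ref{sec:contract}, Theorem~\ref{thm:finitary} in Section~\ref{sec:finitary}, and Theorem~\ref{thm:main} with its consequences in Section~\ref{sec:nearly}.

\section{Preliminaries}\label{sec:pre}

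For matroids we follow~\cite{axioms}. We write $N.W$ for $N/(E\sm W)$. Minors of finitary matroids are finitary. For $B\se W\se E$,
\begin{equation}\label{eqn:circuit}
\text{$B$ is independent in $N.W$ iff no circuit $O$ of $N$ has $\emptyset\ne O\cap W\se B$.}
\end{equation}

A \emph{pair} is an ordered pair $\Pi=(M,N)$ of matroids on a common ground set, usually called $E$. It is \emph{finitary} if both matroids are. We put $\Pi|X=(M|X,N|X)$ and $\Pi/X=(M/X,N/X)$. The pair is \emph{matchable} if some set is independent in $M$ and spanning in $N$.

\subsection{Clubs and models}

Let $\lambda$ be regular and uncountable, and let $[E]^{<\lambda}$ consist of the subsets of $E$ of size less than $\lambda$. A \emph{club} is a set $\C\se[E]^{<\lambda}$ that is cofinal under inclusion and closed under unions of non-empty chains of fewer than $\lambda$ sets. We need the following standard facts~\cite[Chapter~8]{Jech}.
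\begin{enumerate}[(C.1)]
\item Finite intersections of clubs are clubs. If $\C$ is a club and $Z\in[E]^{<\lambda}$, then $\C[Z]:=\{X\in\C\mid Z\se X\}$ is a club.
\item Given a club $\C_R$ for each finite $R\se E$, the sets $X$ that lie in $\C_R$ for all finite $R\se X$ form a club.
\item Given $f\colon[E]^{<\omega}\to[E]^{<\lambda}$, the sets $X\in[E]^{<\lambda}$ that are \emph{closed under $f$}, meaning that $f(s)\se X$ for all finite $s\se X$, form a club. Every club includes one of this form.
\end{enumerate}
A statement holds for \emph{almost all countable $Y\se E$} if it holds on a club of $[E]^{<\omega_1}$.

By a \emph{model} we mean a countable elementary submodel $\HH$ of $H(\theta)$, for a sufficiently large regular $\theta$; see~\cite{Soukup}. If $E\in\HH$, then $Y=E\cap\HH$ lies in every club of $[E]^{<\omega_1}$ that belongs to $\HH$. Conversely, almost every countable $Y\se E$ has this form, for a model containing any finitely many prescribed objects. If $\HH$ contains a finitary matroid $M$ on $E$ and a set $X\se E$ as elements, then
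\begin{equation}\label{eqn:model}
(M/X)|(Y\sm X)=(M|Y)/(X\cap Y).
\end{equation}
Indeed, if a finite subset of $Y\sm X$ is dependent in $M/X$, then some circuit of $M$ witnessing this as in~\eqref{eqn:circuit} belongs to $\HH$, and being finite it is a subset of~$Y$.

\subsection{Waves}

The material of this subsection is essentially known~\cite{AZ,BC,JooCountable}, but we need to allow an arbitrary closure operator in place of $\cl_M$.

A \emph{closure operator} is an extensive, monotone and idempotent map $\sigma$ on the subsets of a set. It is \emph{finitary} if every element of $\sigma(A)$ lies in $\sigma(A_0)$ for some finite $A_0\se A$. It \emph{respects} a set $C$ if $e\in\sigma(C-e)$ for all $e\in C$.

Let $N$ be a matroid on $E$, and let $\sigma$ be a closure operator on $E$ or on a superset of $E$. A \emph{$\sigma$-wave in $N$} consists of sets $B\se W\se E$, written $(W,B)$, such that $W\se\sigma(B)$ and $B$ is independent in $N.W$. The set $W$ is its \emph{support}. As $(N/X).W=N.W$, every $\sigma$-wave in $N/X$ is a $\sigma$-wave in $N$.

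A \emph{wave of $\Pi=(M,N)$} is a $\cl_M$-wave in $N$. A circuit of $M$ is \emph{active} if it is contained in $B$ for some wave $(W,B)$ of $\Pi$. We write $\A(\Pi)$ for the set of active circuits, and call $\Pi$ \emph{unhindered} if $\A(\Pi)=\emptyset$. For every wave $(W,B)$ of an unhindered pair,
\begin{equation}\label{eqn:tight}
\text{$B$ is independent in $M$ and spanning in $N.W$.}
\end{equation}
Indeed, if $B$ did not span some $e$ in $N.W$, then $(W,B+e)$ would be a wave with $B+e$ dependent in $M$. Conversely, deleting from $B$ an element of a circuit $C\se B$ of $M$ leaves a wave that does not span $N.W$. Such waves are the hindrances of~\cite{AZ}, so our terminology agrees with the usual one.

\begin{lem}\label{lem:union}
Let $(W_\xi,B_\xi)$, for $\xi<\delta$, be $\sigma$-waves in $N$. Then
\[
W=\bigcup_{\xi<\delta}W_\xi\quad\text{and}\quad B=\bigcup_{\xi<\delta}\Bigl(B_\xi\sm\bigcup_{\eta<\xi}W_\eta\Bigr)
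\]
form a $\sigma$-wave in $N$.
\end{lem}

\begin{proof}
Induction on $\xi$ gives $B_\xi\se\sigma(B)$ and hence $W_\xi\se\sigma(B)$. Suppose that a circuit $O$ of $N$ has $\emptyset\neq O\cap W\se B$. For the least $\xi$ such that $O$ meets $W_\xi$ we get $O\cap W_\xi\se B_\xi$, contrary to~\eqref{eqn:circuit}.
\end{proof}

We say that $(W,B)$ is obtained by \emph{merging} the given waves in the given order. In particular, there is a largest support of a $\sigma$-wave. The largest support of a wave of $\Pi$ is denoted by $W(\Pi)$.

\begin{lem}\label{lem:waves}
Let $\Pi=(M,N)$ be a pair, let $W=W(\Pi)$, and let $\Pi'=(M/W,N|(E\sm W))$.
\begin{enumerate}[(a)]
\item $\Pi'$ is unhindered.
\item If $\Pi'$ is matchable, then $\Pi$ has the intersection property.
\item If $\Pi$ is unhindered and has the intersection property, then it is matchable.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(W,B)$ be a wave of $\Pi$. Passing to a subset, we may assume that $B$ is independent in $M$.

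(a) If $(W',B')$ is a wave of $\Pi'$, then $(W\cup W',B\cup B')$ is a wave of $\Pi$ by~\eqref{eqn:circuit}. Hence $W'=\emptyset$.

(b) Take a base $A$ of $N|(E\sm W)$ that is independent in $M/W$. Then $B\cup A$ is independent in both matroids, and $\cl_M(B)\cup\cl_N(A)=E$.

(c) Let $I=J_1\cup J_2$ witness the intersection property, and put $V=\cl_M(J_1)$. Then $J_2$ is a base of $N|(E\sm V)$, so $(V,J_1)$ is a wave. By~\eqref{eqn:tight}, $J_1$ spans $N.V$, and so $I$ spans $N$.
\end{proof}

\subsection{Exchanges}

We use the following variant of the classical augmenting path argument. Let $J$ be a common independent set of a pair $(M,N)$. If $e\notin\cl_N(J)$ and $J+e$ contains a circuit $C$ of $M$, then $J+e-f$ is a common independent set for each $f\in C$. We say that it arises from $J$ by an \emph{exchange along $C$}. A common independent set $I$ is \emph{unimprovable} if no common independent set $J$ satisfies $|I\sm J|<|J\sm I|<\infty$.

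\begin{lem}\label{lem:exchange}
Let $I$ be unimprovable, and let $\J$ consist of the sets obtainable from $I$ by finitely many exchanges. Let $\OO$ be the set of circuits along which some member of $\J$ admits an exchange, and let $R=\bigcup_{J\in\J}(E\sm\cl_N(J))$. Then
\begin{enumerate}[(a)]
\item every member of $\OO$ is a subset of $R$;
\item $R\se\sigma(I\cap R)$ for every closure operator $\sigma$ respecting all members of $\OO$;
\item $E\sm R\se\cl_N(I\sm R)$.
\end{enumerate}
In particular, taking $\sigma=\cl_M$, the pair has the intersection property.
\end{lem}

\begin{proof}
Consider an exchange from $J\in\J$ to $J'=J+e-f$ along $C$. Note that $J+e$ is independent in $N$. For each $g\in C$, the set $J+e-g$ belongs to $\J$ and does not span $g$ in $N$. This proves~(a).

It follows that $\sigma(J\cap R)=\sigma((J+e)\cap R)=\sigma(J'\cap R)$. So $\sigma(J\cap R)=\sigma(I\cap R)$ for all $J\in\J$. Given $e\in R$, choose $J\in\J$ with $e\notin\cl_N(J)$. Since $|J\sm I|=|I\sm J|<\infty$ and $I$ is unimprovable, $J+e$ contains a circuit of $M$. This circuit contains $e$ and belongs to $\OO$, so $e\in\sigma(J\cap R)$. This proves~(b).

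For~(c), let $y\notin R\cup I$, and let $O$ be the circuit of $N$ in $I+y$. By~(a), no member of $\J$ contains $y$. We claim that every member of $\J$ includes $O-y$. Suppose that $J$ does, and let $J'=J+e-f$ arise by an exchange. Then $O$ is the only circuit of $N$ in $J+e+y$. As $y\notin R$, the subset $J'+y$ contains a circuit of $N$, which must be $O$. This proves the claim. Consequently $O-y$ avoids $R$, and $y\in\cl_N(I\sm R)$.
\end{proof}

\begin{lem}\label{lem:core}
For every $C\in\A(\Pi)$ there is a wave $(R,B)$ of $\Pi$ with $C\se B$ that is also a $\sigma$-wave for every closure operator $\sigma$ respecting all members of $\A(\Pi)$.
\end{lem}

\begin{proof}
Let $(W,B_0)$ be a wave with $C\se B_0$. Pick $e\in C$ and extend $C-e$ to a base $I$ of $M|B_0$. Then $I$ is a base of $M|W$, and hence an unimprovable common independent set of $(M|W,N.W)$. Apply Lemma~\ref{lem:exchange} to this pair.

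Every $J\in\J$ is a base of $M|W$. So $(W,J+x)$ is a wave of $\Pi$ whenever $J+x$ is independent in $N.W$, and thus $\OO\se\A(\Pi)$. Moreover $C\in\OO$, because $I+e\se B_0$. By~(a), the set $B=(I\cap R)+e$ satisfies $C\se B\se R$. Since $I+e$ is independent in $N.W$, part~(c) shows that $B$ is independent in $(N.W)/(W\sm R)=N.R$. Finally, (b) gives $R\se\sigma(B)$ for every $\sigma$ as in the statement, including $\cl_M$.
\end{proof}

\section{From hindered contractions to a hindrance}\label{sec:contract}

Our aim here is Theorem~\ref{thm:contract}. A wave of $\Pi/X$ spans its support only with the help of $X$. We show first that, for most $X$, this help can be replaced by active circuits of further contractions. We then insert such circuits, a few at a time, until no help is needed.

\subsection{A closure operator}\label{sec:closure}

Fix a finitary matroid $M$ on $E$, a regular uncountable cardinal $\lambda$, and for each $X\in[E]^{<\lambda}$ a possibly empty set $\OO_X$ of circuits of $M/X$. Clubs in this section are clubs of $[E]^{<\lambda}$.

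A \emph{string} in a club $\C$ is a sequence $(X_1,C_1),\dots,(X_n,C_n)$, where $n\ge0$, such that
\[
X_i\in\C,\qquad C_i\in\OO_{X_i},\qquad C_1\cup\dots\cup C_{i-1}\se X_i\qquad\text{for all $i$.}
\]
Its \emph{trace} is the finite set $C_1\cup\dots\cup C_n$. Let $\T(\C)$ be the set of all traces of strings in $\C$. As $C_i$ avoids $X_i$, the members of $\T(\C[Z])$ avoid $Z$. Concatenating strings shows that
\begin{equation}\label{eqn:concat}
\text{if $T\in\T(\C)$ and $T'\in\T(\C[T])$, then $T\cup T'\in\T(\C)$.}
\end{equation}
For finite $A\se E$ define
\begin{equation}\label{eqn:sigma}
\sigma(A)=\bigcap_{\C\text{ club}}\ \bigcup_{T\in\T(\C)}\cl_M(A\cup T).
\end{equation}
For infinite $A$, let $\sigma(A)$ be the union of the sets $\sigma(A_0)$ with $A_0\se A$ finite. This operator plays the part of the popular vertices of~\cite{Aharoni,AB} and of the popularity matroid of~\cite{JooWaste}. The latter is built from $\Delta$-systems of circuits, and part~(b) below is a counterpart of the key lemma of that paper.

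\begin{lem}\label{lem:sigma}
There is a club $\D$ such that the following hold.
\begin{enumerate}[(a)]
\item $\sigma$ is a finitary closure operator.
\item $\sigma$ respects every $C\in\OO_X$ with $X\in\D$.
\item If $\OO_X\neq\emptyset$ for some $X\in\D$, then some member of $\T(\D)$ is dependent in $M$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Only idempotence needs proof. It suffices to show that $e\in\sigma(A)$ whenever $A$ is finite, $a_1,\dots,a_k\in\sigma(A)$ and $e\in\sigma(\{a_1,\dots,a_k\})$. Given a club $\C$, choose $T_0\in\T(\C)$ with $e\in\cl_M(\{a_1,\dots,a_k\}\cup T_0)$. Then choose successively $T_i\in\T(\C[T_0\cup\dots\cup T_{i-1}])$ with $a_i\in\cl_M(A\cup T_i)$. The union $T$ of these sets lies in $\T(\C)$ by~\eqref{eqn:concat}, and $e\in\cl_M(A\cup T)$.

(b) For finite $R,T\se E$ put $\rank(R\mid T)=\rank_M(R\cup T)-\rank_M(T)$. This is an integer between $0$ and $|R|$, and by submodularity it does not increase when $T$ grows. Let
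\[
\rho(R)=\max_{\C\text{ club}}\ \min_{T\in\T(\C)}\rank(R\mid T),
\]
and let $\D_R$ be a club attaining the maximum. By (C.2), the sets $X$ that lie in $\D_R$ for all finite $R\se X$ form a club $\D$.

Let $X\in\D$ and $e\in C\in\OO_X$. As $M$ is finitary, there is a finite $R\se X$ with $e\in\cl_M(R\cup(C-e))$. Let $\C$ be any club. By the definition of $\rho(R)$, some $T\in\T((\C\cap\D_R)[C])$ has $\rank(R\mid T)\le\rho(R)$. Since $X\in\D_R$, we have $C\cup T\in\T(\D_R)$ by~\eqref{eqn:concat}. With $A=(C-e)\cup T$ we obtain
\[
\rho(R)\le\rank(R\mid A+e)\le\rank(R\mid A)\le\rank(R\mid T)\le\rho(R).
\]
So equality holds throughout. The choice of $R$ gives $\rank_M(R\cup A+e)=\rank_M(R\cup A)$, and therefore $\rank_M(A+e)=\rank_M(A)$. Thus $e\in\cl_M((C-e)\cup T)$. As $T\in\T(\C)$ and $\C$ was arbitrary, $e\in\sigma(C-e)$.

(c) Let $X\in\D$ and $e\in C\in\OO_X$. By~(b) there is a $T\in\T(\D[C])$ with $e\in\cl_M((C-e)\cup T)$. As $e\notin T$, the set $C\cup T\in\T(\D)$ is dependent.
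\end{proof}

\subsection{Building the hindrance}

\begin{proof}[Proof of Theorem~\ref{thm:contract}]
Let $\Pi=(M,N)$, and call a set \emph{small} if it has fewer than $\lambda$ elements. Take $\sigma$ and $\D$ from Section~\ref{sec:closure} for the sets $\OO_X=\A(\Pi/X)$. Suppose for a contradiction that $\Pi/X$ is hindered for some $X\in\D$. By Lemma~\ref{lem:sigma}(c), some $T_0\in\T(\D)$ is dependent in $M$. We shall construct a wave $(W,B)$ of $\Pi$ with $T_0\se B$. All $\sigma$-waves in this proof are $\sigma$-waves in $N$.

Our supply of $\sigma$-waves comes from the following statement.
\begin{equation}\label{eqn:supply}
\parbox{0.85\textwidth}{\sl If $Z$ is small and $T\in\T(\D[Z])$, then there are a $\sigma$-wave $(W',B')$ and a small set $D'\se W'$ such that $T\se B'$, $W'\cap Z=\emptyset$ and $W'\se\cl_M(B'\cup D')$.}
\end{equation}
To prove it, let $(X_1,C_1),\dots,(X_n,C_n)$ be a string in $\D[Z]$ with trace $T$, and put $X^+=X_1\cup\dots\cup X_n$. By Lemmas~\ref{lem:core} and~\ref{lem:sigma}(b), each $\Pi/X_i$ has a wave $(R_i,F_i)$ with $C_i\se F_i$ that is also a $\sigma$-wave. It is a $\tau$-wave as well, for the closure operator $\tau(A)=\cl_M(A\cup X^+)$. Merge these waves in the order $n,n-1,\dots,1$. The result $(W',B')$ is both a $\sigma$-wave and a $\tau$-wave. Since $R_i$ avoids $X_i\supseteq Z\cup C_1\cup\dots\cup C_{i-1}$, we have $W'\cap Z=\emptyset$ and $T\se B'$. Let $D'$ be a base of $(M|W')/B'$. In the finitary matroid $M/B'$ it is independent and spanned by the small set $X^+\sm B'$, so it is small. This proves~\eqref{eqn:supply}.

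We now define sets $W_\alpha$, $B_\alpha$, $Z_\alpha$, $D_\alpha$ for $\alpha\le\lambda$, and elements $e_\alpha\in D_\alpha$ for $\alpha<\lambda$. The set $Z_\alpha$ is the part of $B_\alpha$ that will never be changed, and $D_\alpha$ records the elements whose spanning in $M$ we have to arrange. The requirements are these.
\begin{enumerate}[(W.1)]
\item $(W_\alpha,B_\alpha)$ is a $\sigma$-wave, $Z_\alpha\se B_\alpha$, and $D_\alpha\se W_\alpha\se\cl_M(B_\alpha\cup D_\alpha)$.
\item The sets $W_\alpha$, $Z_\alpha$ and $D_\alpha$ increase with $\alpha$, with unions taken at limits. For $\alpha<\lambda$, the sets $Z_\alpha$ and $D_\alpha$ are small.
\item $B_\alpha\sm B_{\alpha+1}\se D_{\alpha+1}\cap\sigma(Z_{\alpha+1})$.
\item $e_\alpha\in\cl_M(Z_{\alpha+1})$.
\end{enumerate}
We also ensure that every element of $D_\lambda$ occurs as some $e_\alpha$. To this end, split $\lambda$ into unbounded sets $L_\beta$, for $\beta<\lambda$. Once $D_\beta$ is defined, list it, with repetitions, as $(e_\alpha\mid\alpha\in L_\beta,\ \alpha\ge\beta)$. For $\alpha\in L_\beta$ with $\alpha<\beta$, take any $e_\alpha\in D_0$.

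\medskip\noindent
\textbf{The start.}
Apply~\eqref{eqn:supply} with $Z=\emptyset$ and $T=T_0$. Put $(W_0,B_0)=(W',B')$, $Z_0=T_0$ and $D_0=D'\cup T_0$.

\medskip\noindent
\textbf{Successor steps.}
As $e_\alpha\in\sigma(B_\alpha)$, there is a finite $A\se B_\alpha$ with $e_\alpha\in\sigma(A)$. By~\eqref{eqn:sigma}, some $T\in\T(\D[Z_\alpha\cup A])$ has $e_\alpha\in\cl_M(A\cup T)$. Take $W'$, $B'$ and $D'$ from~\eqref{eqn:supply} for $Z_\alpha\cup A$ and $T$. Put
\[
W_{\alpha+1}=W_\alpha\cup W',\qquad B^{\rm old}=B_\alpha\cup(B'\sm W_\alpha),\qquad B^{\rm new}=B'\cup(B_\alpha\sm W').
\]
By Lemma~\ref{lem:union}, each of $B^{\rm old}$ and $B^{\rm new}$ forms a $\sigma$-wave with $W_{\alpha+1}$. Both include $Z_\alpha\cup A$, and $T\se B^{\rm new}$.

We pass from $B^{\rm old}$ to $B^{\rm new}$ on a countable set only. Extend $B^{\rm old}$ to a base $H$ of $N'=N.W_{\alpha+1}$. Since $\sigma$ and $N'$ are finitary, closing off in $\omega$ steps yields a countable set $U$ with $T\se U\se W_{\alpha+1}$ such that
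\begin{equation}\label{eqn:U}
U\se\sigma(B^{\rm new}\cap U)\quad\text{and}\quad U\se\cl_{N'}(H\cap U).
\end{equation}
Define
\begin{align*}
B_{\alpha+1}&=(B^{\rm old}\sm U)\cup(B^{\rm new}\cap U),\\
Z_{\alpha+1}&=Z_\alpha\cup A\cup(B^{\rm new}\cap U),\\
D_{\alpha+1}&=D_\alpha\cup D'\cup U.
\end{align*}
By~\eqref{eqn:U}, $H\cap U$ is a base of $N'|U$, so $B^{\rm old}\sm U\se H\sm U$ is independent in $N'/U$. As $B^{\rm new}\cap U$ is independent in $N'|U$, the set $B_{\alpha+1}$ is independent in $N'$. Also by~\eqref{eqn:U}, $\sigma(B_{\alpha+1})$ includes $B^{\rm old}$ and hence $W_{\alpha+1}$. So we have a $\sigma$-wave, and clearly $Z_{\alpha+1}\se B_{\alpha+1}$.

The set $B_{\alpha+1}\cup D_{\alpha+1}$ includes $B^{\rm old}\cup D_\alpha\cup D'$. In $M$ it therefore spans $W_\alpha$, hence $B'$, and hence $W'$. This completes (W.1). Condition (W.2) is clear, (W.3) follows from $B_\alpha\sm B_{\alpha+1}\se U$ and~\eqref{eqn:U}, and (W.4) from $A\cup T\se Z_{\alpha+1}$.

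\medskip\noindent
\textbf{Limit steps.}
For a limit $\alpha\le\lambda$, define $W_\alpha$, $Z_\alpha$ and $D_\alpha$ as unions. Then (W.2) holds because $\lambda$ is regular. Let $B_\alpha$ consist of the elements that lie in $B_\beta$ for all sufficiently large $\beta<\alpha$. Then $Z_\alpha\se B_\alpha$.

If a circuit $O$ of $N$ had $\emptyset\ne O\cap W_\alpha\se B_\alpha$, then, being finite, it would have $\emptyset\ne O\cap W_\beta\se B_\beta$ for some $\beta<\alpha$. So $B_\alpha$ is independent in $N.W_\alpha$ by~\eqref{eqn:circuit}.

Let $\beta<\alpha$ and $b\in B_\beta\sm B_\alpha$. The least $\gamma>\beta$ with $b\notin B_\gamma$ is not a limit, by our definition at limits. So (W.3) gives $b\in D_\alpha\cap\sigma(Z_\alpha)$. Thus $B_\beta\se\sigma(B_\alpha)$ and $B_\beta\se B_\alpha\cup D_\alpha$. By (W.1) for $\beta$, both $\sigma(B_\alpha)$ and $\cl_M(B_\alpha\cup D_\alpha)$ include $W_\beta$. As $\beta<\alpha$ was arbitrary, (W.1) holds for $\alpha$.

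\medskip
At the end, (W.4) gives $D_\lambda\se\cl_M(B_\lambda)$. By (W.1), $(W_\lambda,B_\lambda)$ is therefore a wave of $\Pi$. But $B_\lambda$ includes the dependent set $T_0$, although $\Pi$ is unhindered.
\end{proof}

\section{From countable to arbitrary ground sets}\label{sec:finitary}

This section contains the proof of Theorem~\ref{thm:finitary}. By Lemma~\ref{lem:waves}, we have to show that unhindered finitary pairs are matchable. Restrictions of an unhindered pair may be hindered, so Theorem~\ref{thm:joo} does not immediately make them matchable. We therefore study a second class of pairs alongside the unhindered ones: a finitary pair $\Pi$ is \emph{locally unhindered} if $\Pi|Y$ is unhindered for almost all countable $Y\se E$.

\subsection{Countable restrictions}

Almost all countable restrictions of a pair agree about their waves. This is an instance of the zero-one law behind Kueker's countable approximations~\cite{Kueker}, and we prove it by the usual analysis of a closed game.

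\begin{lem}\label{lem:zeroone}
For every finitary pair $\Pi=(M,N)$ there are a set $W_\omega(\Pi)\se E$ and a set $\A_\omega(\Pi)$ of circuits of $M$ such that almost all countable $Y\se E$ satisfy
\[
W(\Pi|Y)=W_\omega(\Pi)\cap Y\quad\text{and}\quad\A(\Pi|Y)=\{C\in\A_\omega(\Pi)\mid C\se Y\}.
\]
In particular, $\Pi$ is locally unhindered if and only if $\A_\omega(\Pi)=\emptyset$.
\end{lem}

\begin{proof}
A \emph{position} is a triple $p=(W,B,U)$ of finite subsets of $E$ such that $B\se W$, $W\cap U=\emptyset$, and $B$ is independent in $N/U$. An \emph{extension} of $p$ is a position that includes $p$ in each coordinate. We say that $p$ \emph{settles} $e$ if $e\in U$ or $e\in W\cap\cl_M(B)$.

By recursion on the ordinal $\gamma$, call $p$ \emph{$\gamma$-dead} if there is an $e\in E$ such that every extension of $p$ settling $e$ is $\beta$-dead for some $\beta<\gamma$. If $p$ is $\gamma$-dead for some $\gamma$, call it \emph{dead}, call the least such $\gamma$ its \emph{height}, and fix an element $e_p$ witnessing this value. Otherwise $p$ is \emph{alive}. In that case we can fix, for each $e\in E$, an extension $q(p,e)$ of $p$ that is alive and settles $e$.

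By (C.3), almost every countable $Y$ is closed under the maps $p\mapsto e_p$ and $(p,e)\mapsto q(p,e)$. Let $Y$ be such a set. A wave $(W',B')$ of $\Pi|Y$ \emph{realizes} a position $(W,B,U)$ inside $Y$ if $W\se W'$, $B\se B'$ and $U\cap W'=\emptyset$. We claim that a position inside $Y$ is alive if and only if some wave of $\Pi|Y$ realizes it.

Starting from a position that is alive, use $q$ to settle the elements of $Y$ one after another. Let $(W',B',U')$ be the union of the resulting positions. Then $W'$ and $U'$ partition $Y$, and $W'\se\cl_M(B')$. As $N$ is finitary, $B'$ is independent in $N/U'$. So $(W',B')$ is a wave as required.

Conversely, suppose that a wave $(W',B')$ of $\Pi|Y$ realizes a dead position, and choose such a position $p=(W,B,U)$ of least height. We have $e_p\in Y$. If $e_p\notin W'$, add $e_p$ to $U$. Otherwise choose a finite $F\se B'$ spanning $e_p$ in $M$, add $F$ to $B$, and add $F+e_p$ to $W$. Either way we obtain an extension of $p$ that settles $e_p$ and is realized by $(W',B')$. It is dead and of smaller height, a contradiction.

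Now let $W_\omega(\Pi)$ consist of those $e$ for which $(\{e\},\emptyset,\emptyset)$ is alive, and let $\A_\omega(\Pi)$ consist of the circuits $C$ of $M$ for which $(C,C,\emptyset)$ is a position and is alive.
\end{proof}

Theorem~\ref{thm:contract} has the following local counterpart.

\begin{lem}\label{lem:local}
If $\Pi$ is locally unhindered and $\lambda$ is regular and uncountable, then $\Pi/X$ is locally unhindered for all $X$ in some club of $[E]^{<\lambda}$.
\end{lem}

\begin{proof}
Let $\Pi=(M,N)$. Take $\sigma$ and $\D$ from Section~\ref{sec:closure}, this time for the sets $\OO_X=\A_\omega(\Pi/X)$. Suppose that $\OO_X\neq\emptyset$ for some $X\in\D$. By Lemma~\ref{lem:sigma}(c), some $T_0\in\T(\D)$ is dependent in $M$. Let $\HH$ be a model containing $\Pi$, $\D$, $T_0$ and the map $X\mapsto\OO_X$, and put $Y=E\cap\HH$. Then $\Pi|Y$ is unhindered. We shall contradict this. All $\sigma$-waves in this proof are $\sigma$-waves in $N|Y$.

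Let $X\in\D\cap\HH$. By elementarity, $\HH$ contains a club witnessing Lemma~\ref{lem:zeroone} for $\Pi/X$, and $Y\sm X$ belongs to this club. Together with~\eqref{eqn:model} this gives
\begin{equation}\label{eqn:active}
\A\bigl((\Pi|Y)/(X\cap Y)\bigr)=\{C\in\OO_X\mid C\se Y\}.
\end{equation}
We deduce an analogue of~\eqref{eqn:supply}.
\begin{equation}\label{eqn:localsupply}
\parbox{0.85\textwidth}{\sl If $Z,T\se Y$ are finite and $T\in\T(\D[Z])$, then there is a $\sigma$-wave $(W',B')$ with $T\se B'$ and $W'\cap Z=\emptyset$.}
\end{equation}
Indeed, $Z$ and $T$ belong to $\HH$, and hence so does some string $(X_1,C_1),\dots,(X_n,C_n)$ in $\D[Z]$ with trace $T$. By~\eqref{eqn:active} and Lemmas~\ref{lem:core} and~\ref{lem:sigma}(b), there are $\sigma$-waves $(R_i,F_i)$ with $C_i\se F_i$ and $R_i\se Y\sm X_i$. Merging them in the order $n,n-1,\dots,1$ proves~\eqref{eqn:localsupply}.

Let $W\se Y$ be the largest support of a $\sigma$-wave. Call a finite set \emph{good} if it is contained in $B'$ for some $\sigma$-wave $(W',B')$. By Lemma~\ref{lem:union} we may always take $W'=W$ here. By~\eqref{eqn:localsupply} with $Z=\emptyset$, the set $T_0$ is good.

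We claim that for every good set $Z$ and every $e\in W$, some good superset of $Z$ spans $e$ in $M$. Take a $\sigma$-wave $(W,B)$ with $Z\se B$, and a finite set $A$ with $Z\se A\se B$ and $e\in\sigma(A)$. By~\eqref{eqn:sigma}, some $T\in\T(\D[A])$ has $e\in\cl_M(A\cup T)$. By elementarity we may choose $T$ in $\HH$, so that $T\se Y$. Merge the wave given by~\eqref{eqn:localsupply} for $A$ and $T$ with $(W,B)$, in this order. The result shows that $A\cup T$ is good, as claimed.

Since $W$ is countable, there is an increasing sequence of good sets, starting with $T_0$, whose union $B^+$ spans $W$ in $M$. Every good set is independent in the finitary matroid $(N|Y).W$, and hence so is $B^+$. Thus $(W,B^+)$ is a wave of $\Pi|Y$ with $T_0\se B^+$, and $\Pi|Y$ is hindered.
\end{proof}

\subsection{The induction on cardinality}

The diagonal argument in the last case of the next proof is of the kind familiar from Shelah's singular compactness theorem~\cite{Shelah}.

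\begin{lem}\label{lem:lift}
Let $\K$ be a class of finitary pairs. Suppose that every $\Pi\in\K$, with ground set $E$ say, satisfies the following.
\begin{enumerate}[(K.1)]
\item $\Pi|Y$ is matchable for almost all countable $Y\se E$.
\item For every regular uncountable $\mu$ there is a club $\D_\mu$ of $[E]^{<\mu}$ such that $\Pi/X\in\K$ for all $X\in\D_\mu$.
\end{enumerate}
Then every pair in $\K$ is matchable.
\end{lem}

\begin{proof}
We prove the following by induction on the regular uncountable cardinal $\lambda$.
\begin{equation}\label{eqn:induction}
\parbox{0.85\textwidth}{\sl For every $\Pi\in\K$, every club $\C$ of $[E]^{<\lambda}$ has a member $X$ for which $\Pi|X$ is matchable.}
\end{equation}
This suffices, because $\{E\}$ is a club when $\lambda>|E|$. For $\lambda=\omega_1$ it follows from (K.1). So let $\lambda>\omega_1$, and fix $\Pi=(M,N)$ and $\C$.

Call $X'\supseteq X$ a \emph{matchable extension} of $X$ if $(\Pi/X)|(X'\sm X)$ is matchable. Let $\mu<\lambda$ be regular and uncountable, and let $X\in[E]^{<\mu}$ satisfy $\Pi/X\in\K$. Then
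\begin{equation}\label{eqn:extend}
\text{every club $\C'$ of $[E]^{<\mu}$ contains a matchable extension of $X$.}
\end{equation}
This is the induction hypothesis for $\Pi/X$ and the club $\{X'\sm X\mid X'\in\C'[X]\}$.

We shall build a chain $(X_i\mid i\le\delta)$ with $X_0=\emptyset$ and $X_\delta\in\C$, taking matchable extensions at successors and unions at limits. This proves~\eqref{eqn:induction}. Indeed, let $J_i\se X_{i+1}\sm X_i$ witness that the $i$th extension is matchable. By induction on $j\le\delta$, the set $\bigcup_{i<j}J_i$ spans $X_j$ in $N$ and, as $M$ is finitary, is independent in $M$.

\medskip\noindent
\textbf{Case 1: $\lambda$ is a limit cardinal.}
Let $\delta=\omega$. Given $X_n$, choose $Y_n\in\C[X_n]$ and a regular uncountable $\mu$ with $|Y_n|<\mu<\lambda$. By~\eqref{eqn:extend} there is a matchable extension $X_{n+1}\in\D_\mu[Y_n]$ of $X_n$. Then $X_\omega$ is the union of the increasing sets $Y_n$, so it lies in $\C$.

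\medskip\noindent
\textbf{Case 2: $\lambda=\kappa^+$ with $\kappa$ regular.}
Here $\kappa$ is uncountable. Let $\delta=\kappa$, and take a function $f$ for $\C$ as in (C.3). Write each $f(s)$ as an increasing union of sets $f_i(s)$, for $i<\kappa$, of size less than $\kappa$. Given $X_i$ of size less than $\kappa$, let $Z_i$ be the union of the sets $f_i(s)$ with $s\se X_i$ finite. Use~\eqref{eqn:extend} to find a matchable extension $X_{i+1}\in\D_\kappa[Z_i]$ of $X_i$. At limits below $\kappa$ the chain stays in $\D_\kappa$, so the construction can continue. The set $X_\kappa$ has size at most $\kappa$ and is closed under $f$, so it lies in $\C$.

\medskip\noindent
\textbf{Case 3: $\lambda=\kappa^+$ with $\kappa$ singular.}
Let $\delta$ be the cofinality of $\kappa$. Choose a continuous, strictly increasing sequence $(\kappa_i\mid i\le\delta)$ of cardinals with $\kappa_0\ge\delta$ and $\kappa_\delta=\kappa$. Put $\C_i=\D_{\kappa_i^+}$ for $i<\delta$, and $\C_\delta=\C$. We arrange that $X_i\in\C_i$ for all $i>0$.

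For each limit $j\le\delta$ take a function $f_j$ for $\C_j$ as in (C.3). Since $|f_j(s)|\le\kappa_j=\sup_{i<j}\kappa_i$, we can write $f_j(s)$ as an increasing union of sets $f_{j,i}(s)$, for $i<j$, with $|f_{j,i}(s)|\le\kappa_i$. Given $X_i$, let
\[
Z_i=\bigcup\{f_{j,i}(s)\mid i<j\le\delta,\ j\text{ a limit},\ s\se X_i\text{ finite}\}.
\]
Then $|Z_i|\le\kappa_i$. By~\eqref{eqn:extend} there is a matchable extension $X_{i+1}\in\C_{i+1}[Z_i]$ of $X_i$. For a limit $j\le\delta$, the union $X_j$ has size at most $\kappa_j$ and is closed under $f_j$. So $X_j\in\C_j$, as required.
\end{proof}

\subsection{Two applications of the induction}

\begin{proof}[Proof of Theorem~\ref{thm:finitary}]
The class of locally unhindered pairs satisfies (K.1) by Theorem~\ref{thm:joo} and Lemma~\ref{lem:waves}(c), and it satisfies (K.2) by Lemma~\ref{lem:local}. So Lemma~\ref{lem:lift} shows that
\begin{equation}\label{eqn:first}
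\text{every locally unhindered pair is matchable.}
\end{equation}

Next we verify (K.1) for an unhindered finitary pair $\Pi=(M,N)$. Apply Lemma~\ref{lem:zeroone} to the reversed pair $(N,M)$, and put
\[
U=W_\omega((N,M)),\qquad V=E\sm U,\qquad \Sigma=(N/U,\,M|V).
\]
Let $\HH$ be any model containing $\Pi$ and $U$, and let $Y=E\cap\HH$. Then $U\cap Y$ is the largest support of a wave of $(N|Y,M|Y)$. By~\eqref{eqn:model},
\[
\Sigma|(V\cap Y)=\bigl((N|Y)/(U\cap Y),\ M|(Y\sm U)\bigr),
\]
and this pair is unhindered by Lemma~\ref{lem:waves}(a). Almost every countable subset of $V$ has the form $V\cap\HH$ for such a model. Hence $\Sigma$ is locally unhindered.

By~\eqref{eqn:first}, some $B\se V$ is independent in $N/U=N.V$ and spans $M|V$. In other words, $(V,B)$ is a wave of $\Pi$. As $\Pi$ is unhindered, \eqref{eqn:tight} shows that $B$ is independent in $M$ and that $B\cup U$ spans $N$.

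Now suppose that $\HH$ also contains $B$. By elementarity, $(B\cup U)\cap Y$ spans $N|Y$. Let $(U\cap Y,A)$ be a wave of $(N|Y,M|Y)$. Thus $A$ spans $U\cap Y$ in $N$ and is independent in $(M|Y)/(V\cap Y)$. It follows that $A\cup(B\cap Y)$ spans $N|Y$ and is independent in $M$. So $\Pi|Y$ is matchable, which proves (K.1).

The class of unhindered finitary pairs also satisfies (K.2), by Theorem~\ref{thm:contract}. By Lemma~\ref{lem:lift}, all its members are matchable. Parts~(a) and~(b) of Lemma~\ref{lem:waves} now give the intersection property for every finitary pair.
\end{proof}

\section{Nearly finitary matroids and their duals}\label{sec:nearly}

Two reductions lead from Theorem~\ref{thm:finitary} to Theorem~\ref{thm:main}. The first allows finite errors, and the second separates the two kinds of summand.

\subsection{Two nearly finitary matroids}

That finite errors are harmless was shown by Bowler, Carmesin, Wojciechowski and Ghaderi~\cite{almost}; compare also the countable result in~\cite{JooCountable}. The case we need follows quickly from Lemma~\ref{lem:exchange}.

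\begin{pro}\label{pro:nearly}
Every two nearly finitary matroids $M$ and $N$ on a set $E$ have the intersection property.
\end{pro}

\begin{proof}
By Theorem~\ref{thm:finitary}, some $I=J_1\cup J_2$ witnesses the intersection property for $M^{\fin}$ and $N^{\fin}$. Put $W=\cl_{M^{\fin}}(J_1)$. Then $J_1=I\cap W$ spans $W$ in $M$, and $J_2=I\sm W$ spans $E\sm W$ in $N$.

Consider the common independent sets $J$ of $M$ and $N$ whose symmetric difference with $I$ is finite. There is at least one, because $I$ extends to a base of $M^{\fin}$ and to a base of $N^{\fin}$, and both matroids are nearly finitary. For any such $J$, the set $(J\sm I)\cap W$ is independent in $M/(J\cap J_1)$ and is spanned there by the finite set $J_1\sm J$. So $|(J\sm I)\cap W|\le|J_1\sm J|$. In the same way $|(J\sm I)\sm W|\le|J_2\sm J|$.

The integer $|J\sm I|-|I\sm J|$ is therefore at most $0$, and some $J$ maximizes it. This $J$ is unimprovable, and Lemma~\ref{lem:exchange} applies.
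\end{proof}

\subsection{Direct sums}

It is convenient to change to the language of packing and covering.

\begin{lem}[Bowler and Carmesin {\cite[Proposition~3.6]{BC}}]\label{lem:BC}
Matroids $M$ and $N$ on a common ground set have the intersection property if and only if $(M,N^*)$ has a packing/covering partition.
\end{lem}

As in the reductions of~\cite{BC}, we tie copies of an element together by the uniform matroid $U_{1,2}$. A direct sum of copies of $U_{1,2}$ is both finitary and cofinitary, so we may place each tie on whichever side we need it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be the direct sum of a copy of $M$ on $E\times\{1\}$ and a copy of $N^*$ on $E\times\{2\}$. A direct sum of two nearly finitary matroids is nearly finitary. So there is a partition $E\times\{1,2\}=A_1\cup A_2$ with $L=L|A_1\oplus L|A_2$, where $L|A_1$ is nearly finitary and $L|A_2$ is nearly cofinitary.

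Call the sets $\{e\}\times\{1,2\}$ \emph{fibres}. Form a set $E'$ from $E\times\{1,2\}$ by identifying the two elements of each fibre that meets both $A_1$ and $A_2$. The quotient map $\pi$ is injective on each $A_i$. For $i=1,2$, let $L_i$ be the direct sum of the copy of $L|A_i$ on $\pi(A_i)$ and of one copy of $U_{1,2}$ on each fibre contained in $A_{3-i}$. Both matroids have ground set $E'$, and $L_1$ and $L_2^*$ are nearly finitary.

By Proposition~\ref{pro:nearly} and Lemma~\ref{lem:BC}, there are a set $P'\se E'$, disjoint spanning sets $S_i$ of $L_i|P'$, and independent sets $I_i$ of $L_i/P'$ with $I_1\cup I_2=E'\sm P'$. Put
\[
\widehat P=\pi^{-1}(P'),\qquad S=\bigcup_{i=1,2}\bigl(A_i\cap\pi^{-1}(S_i)\bigr),\qquad I=\bigcup_{i=1,2}\bigl(A_i\cap\pi^{-1}(I_i)\bigr).
\]
Then $S$ is a spanning set of $L|\widehat P$, and $I$ is independent in $L/\widehat P$. We claim that
\begin{enumerate}[(F.1)]
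\item every fibre contained in $\widehat P$ has at most one element in $S$;
\item every other fibre avoids $S$ and meets $I$.
\end{enumerate}
For a fibre whose elements were identified, this follows at once from $S_1\cap S_2=\emptyset$ and $I_1\cup I_2=E'\sm P'$. By symmetry it remains to consider a fibre $F\se A_1$. It carries a summand $U_{1,2}$ of $L_2$, and we have $S\cap F=S_1\cap F$ and $I\cap F=I_1\cap F$.

If $F\se P'$, then $S_2$ meets $F$, which gives (F.1). If $F$ avoids $P'$, then it avoids $S_1$ and is not contained in $I_2$, which gives (F.2). Finally, let $F=\{a,b\}$ with $a\in P'$ and $b\notin P'$. Then $a\in S_2$, so $F$ avoids $S_1$. Moreover $b$ is a loop of $L_2/P'$, so $b\in I_1$. Again (F.2) holds.

Let $P$ be the set of those $e\in E$ whose fibre is contained in $\widehat P$. By (F.2) we have $S\se P\times\{1,2\}\se\widehat P$. By (F.1), the two layers of $S$ are therefore disjoint spanning sets of $M|P$ and $N^*|P$. The two layers of $I$ are independent in $M/P$ and $N^*/P$, and by (F.2) their union is $E\sm P$. So $(M,N^*)$ has a packing/covering partition, and Lemma~\ref{lem:BC} finishes the proof.
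\end{proof}

\subsection{Packing, covering and graphic matroids}\label{sec:applications}

The passage from intersection to packing/covering for families follows~\cite{BC}.

\begin{proof}[Proof of Corollary~\ref{cor:pc}]
Given the family $(M_k\mid k\in K)$ on $E$, let $M$ be the direct sum of copies of the $M_k$ on the layers $E\times\{k\}$ of $E\times K$. It is a direct sum of a finitary and a cofinitary matroid. Let $N$ be the finitary matroid on $E\times K$ whose independent sets are those meeting each $\{e\}\times K$ at most once. By Theorem~\ref{thm:main}, some $I=J_1\cup J_2$ witnesses the intersection property for $M$ and $N$.

Let $P$ consist of those $e\in E$ for which $J_2$ avoids $\{e\}\times K$. Since $I$ is independent in $N$, we have $J_1\se P\times K$. Since $\cl_N(J_2)$ avoids $P\times K$, the set $J_1$ spans $P\times K$ in $M$. So the layers of $J_1$ are pairwise disjoint bases of the matroids $M_k|P$. The layers of $J_2$ are then independent in the matroids $M_k/P$, and their union is $E\sm P$.
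\end{proof}

This argument also shows that Theorem~\ref{thm:main} needs a hypothesis on both matroids. Apply it to the two matroids of~\cite{OpenAI}, which have no packing/covering partition. The resulting $M$ and $N$ lack the intersection property, although $N$ is a direct sum of copies of $U_{1,2}$.

In~\cite{ACF}, the intersection property for two finite-cycle matroids, or for two topological-cycle matroids, is obtained for $2$-connected, locally finite graphs with only finitely many disjoint rays. The finite-cycle matroid $M_{FC}(G)$ is finitary and the topological-cycle matroid $M_C(G)$ is cofinitary, so Theorem~\ref{thm:main} removes all three assumptions.

\begin{cor}
Let $G$ and $H$ be graphs with the same edge set. Let $M$ be $M_{FC}(G)$, $M_C(G)$ or the dual of one of these, and let $N$ be $M_{FC}(H)$, $M_C(H)$ or the dual of one of these. Then $M$ and $N$ have the intersection property.\qed
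\end{cor}

\end{document}
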